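\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\def\CC{\mathbb{C}}\def\CCI{\hat{\CC}}\def\RR{\mathbb{R}}\def\RRI{\hat{\RR}}
\def\NN{\mathbb{N}}\def\ZZ{\mathbb{Z}}\def\HH{\mathbb{H}}
\def\PP{\mathbb{P}}\def\EE{\mathbb{E}}
\def\g{\gamma}\def\G{\Gamma}\def\e{\varepsilon}\def\LS{\mathcal{S}}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Var}{Var}\DeclareMathOperator{\dist}{dist}
\begin{document}
\title{Random complex dynamics at an indifferent fixed point:
a flower theorem and random Julia sets whose scaling limits are
Schramm--Loewner evolutions\footnote{2020 Mathematics Subject Classification:
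37F10, 37H12, 60J67. Keywords: random complex dynamics, rational semigroup,
Julia set, parabolic fixed point, SLE.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study i.i.d.\ compositions of rational maps which share an indifferent fixed
point, and we determine the scaling limit of the random Julia set at that point.
For real maps with no mean drift and negative mean Schwarzian derivative, the
limit is chordal SLE$_\kappa$ together with its mirror image, with an explicit
$\kappa$. This needs no hypothesis on the global dynamics if $\kappa<4$ or
$\kappa\geq 8$, and otherwise holds under a condition on the kernel Julia set.
Every $\kappa>0$ occurs for two polynomials of degree at most three; the pair
$z+z^2$, $z-z^2$ gives SLE$_2$. SLE limits also occur for postcritically bounded
polynomial semigroups and, for every $\kappa<4$, for Julia sets which are Jordan
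curves. These results are part of a random version of the Leau--Fatou flower
theorem, in which the limit is a ray, the whole sphere, or the trace of a Loewner
evolution driven by a complex Brownian motion.
\end{abstract}

\section{Introduction}

The iteration theory of Fatou and Julia has two closely related extensions to
families of maps. One is the dynamics of rational semigroups, begun by Hinkkanen
and Martin \cite{HM} and by Ren's group. The other is random complex dynamics,
begun by Forn\ae ss and Sibony \cite{FS}. A main aim of both is to find out which
shapes a Julia set can take once more than one map is allowed. We first fix the
setting.

\begin{df}
Throughout, $\tau$ is a Borel probability measure with compact support $\G$ on
the space of rational maps of degree at least two. Let $G$ be the semigroup
generated by $\G$, let $F(G)$ be its set of normality, and let
$J(G)=\CCI\setminus F(G)$. The {\bf kernel Julia set} \cite{Su11} is
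$J_{\ker}(G)=\bigcap_{g\in G}g^{-1}(J(G))$.

We give $\G^{\NN}$ the measure $\PP=\tau^{\otimes\NN}$ and the shift $\sigma$.
For $\g\in\G^{\NN}$ put $f_{\g,n}=\g_n\circ\cdots\circ\g_1$. Let $F_\g$ be the
set of normality of $\{f_{\g,n}\}_n$. Then $J_\g=\CCI\setminus F_\g$ is the
{\bf random Julia set}.
\end{df}

Sumi \cite{Su10} asked for a classification of the polynomial semigroups with
bounded planar postcritical set, and gave one in the semi-hyperbolic case. In one
of his classes almost every $J_\g$ is a Jordan curve which is not a quasicircle,
although its exterior is a John domain. No single polynomial behaves in this way.
His arguments rely on semi-hyperbolicity, which in that setting makes every $J_\g$
porous and every basin of infinity a John domain \cite{Su06}.

The simplest failure of semi-hyperbolicity that no choice of $\g$ can avoid is an
indifferent fixed point common to all the maps. If such a point lies in $J(G)$, it
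lies in $J_{\ker}(G)$, and its Lyapunov exponent is zero. It is therefore outside
the theory for empty kernel Julia sets \cite{Su11} and for non-zero exponents
\cite{Su21}. Guerini and Peters \cite{GP} proved that it belongs to $F_\g$ almost
surely if and only if the maps are simultaneously linearizable. This leaves the
following question.

\begin{ques}
What does $J_\g$ look like near a common indifferent fixed point?
\end{ques}

For one map with a parabolic point, the Leau--Fatou flower theorem \cite[\S10]{M}
shows that the magnifications of the Julia set converge to a finite union of
rays. In this paper we show that for random maps the answer is, in a large class
of cases, the {\bf Schramm--Loewner evolution} \cite{Sch}.

\begin{ex}
At each step apply $z+z^2$ or $z-z^2$, according to a fair coin. As $R\to\infty$,
the set $R\,J_\g$ converges in law to the union of a chordal SLE$_2$ curve and its
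mirror image. This curve is the scaling limit of loop-erased random walk, and it
has dimension $5/4$ \cite{LSW,Be}. For either map alone the limit is a half-line.
\end{ex}

The limit is universal: it depends on $\tau$ only through the number
\begin{equation}\label{kappa}
\kappa=\frac{3\Var\,g''(0)}{-\EE\,Sg(0)},\qquad
Sg=\frac{g'''}{g'}-\frac32\Bigl(\frac{g''}{g'}\Bigr)^2
\end{equation}
(Theorem~\ref{thmSLE}). We deduce this from a flower theorem which allows complex
coefficients and arbitrary multipliers of modulus one (Theorem~\ref{thmflower}).
We also construct, for each $\kappa<4$, random Julia sets which are Jordan curves
and converge to SLE$_\kappa$. In contrast with the curves of \cite{Su10}, neither
of their sides is a John domain (Theorem~\ref{thmJordan}).

Analogies between SLE and Julia sets have often been drawn, for example in
\cite{DMS}. We know of no earlier result in which SLE is a limit of Julia sets.
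The closest work is that of Bauer \cite{Ba}, who showed that compositions of slit
maps driven by a random walk converge to the SLE maps. Our finite-time
Lemma~\ref{finite} is a statement of that kind. The limiting flow with complex
noise was studied by Gwynne and Pfeffer \cite{GwP}, following unpublished work of
Rohde and Schramm. The angular diffusion and the two exponents used below come
from there.

Convergence for finite time does not locate $J_\g$. That set is determined by the
whole future of each orbit, including the times when the orbit is far from the
fixed point and the maps are not injective. There are three keys to the proof.
First, Sumi's uniform perfectness theorem forces $J_\g$ to come close to every
point of the Loewner trace. Second, a supermartingale controls the distortion of a
small disk for as long as it stays near the fixed point. Here we use Lyapunov
functions in the manner of Lamperti \cite{La}. Third, orbits may leave the
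neighborhood, as they do for $4\leq\kappa<8$. We then show, by exchanging two
consecutive maps in $\g$, that the limiting law of the exit point has no atoms.

Section~\ref{Main} states the results and Section~\ref{Tools} collects tools. The
proofs are in Section~\ref{Proofs} and the examples are in Section~\ref{Const}.

\section{Main results}\label{Main}

Convergence of compact subsets of $\CCI$ refers to the Hausdorff distance $d_H$ of
the spherical metric. We write $D(z,r)$ for a Euclidean disk, $\HH$ for the upper
half-plane, and $\RRI=\RR\cup\{\infty\}$. An SLE trace $\eta$ includes its
endpoints, and $\bar\eta$ is its mirror image in $\RR$.

\begin{thm}\label{thmSLE}
Suppose that every $g\in\G$ has real coefficients and fixes $0$. Suppose that
either $g'(0)=-1$ for all $g\in\G$, or else $g'(0)=1$ for all $g\in\G$ and
$\EE\,g''(0)=0$. Suppose that $\Var g''(0)>0$ and $\EE\,Sg(0)<0$, and define
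$\kappa$ by \eqref{kappa}. If $4\leq\kappa<8$, suppose also that
$J_{\ker}(G)\cap\RRI=\{0\}$.

Then $R\,J_\g$ converges in law to $\eta\cup\bar\eta$ as $R\to\infty$, where
$\eta$ is chordal {\em SLE}$_\kappa$ in $\HH$ from $\infty$ to $0$.
\end{thm}

For the general statement we move the fixed point to $\infty$.

\begin{df}\label{types}
Suppose that every $g\in\G$ fixes $\infty$ with a multiplier $\lambda=\lambda(g)$
of modulus one. Uniformly on $\G$,
\begin{equation}\label{exp}
g(w)=\lambda^{-1}\Bigl(w+a+\frac bw+O(w^{-2})\Bigr)\qquad(w\to\infty).
\end{equation}
Conjugation by a translation replaces $a$ by $a+(1-\lambda)c$ and keeps $\lambda$
and $b$. If $\lambda\not\equiv1$, we use this to normalize $\EE a=0$. Put
$q=\EE a^2$ and $\beta=\EE b$. We say that $\tau$ is of
\begin{itemize}
\item {\bf drift type} if $\lambda\equiv1$ and $\EE a\neq0$;
\item {\bf rotation type} if $\lambda^2\not\equiv1$ and $a\not\equiv0$;
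\item {\bf Loewner type} if $\lambda^2\equiv1$, $\EE a=0$, $a\not\equiv0$ and
$\beta\neq0$.
\end{itemize}
In the Loewner type, if the values of $a$ lie on a line, we rotate the coordinate
so that $a$ is real. If $\beta$ is then real too, we say that $\tau$ is of
{\bf real} Loewner type, and we put $\kappa=2q/\beta$.
\end{df}

\begin{df}
Let $B:[0,\infty)\to\CC$ be continuous with $B_0=0$, and let $\beta\in\CC$. For
$z\neq0$ let $W_t(z)$, $0\leq t<T_z$, be the maximal solution in
$\CC\setminus\{0\}$ of the Loewner equation
\[
W_t(z)=z+B_t+\int_0^t\frac{\beta\,ds}{W_s(z)}.
\]
The {\bf Loewner trace} $\LS(B,\beta)$ is the compact set consisting of $0$,
$\infty$, and the points near which $z\mapsto T_z\in(0,\infty]$ is not constant.
\end{df}

\begin{df}\label{phases}
Let $\tau$ be of Loewner type. For $\theta\in\RR/\pi\ZZ$ put
\[
V(\theta)=\re\bigl((\beta-\tfrac q2)e^{-2i\theta}\bigr),\qquad
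X(\theta)=\re\bigl((\tfrac q2-2\beta)e^{-2i\theta}\bigr),
\]
\[
Lh=d\,h''+\mu h',\qquad d(\theta)=\tfrac12\EE\bigl(\im(ae^{-i\theta})\bigr)^2,
\qquad\mu(\theta)=\im\bigl((\beta-\tfrac q2)e^{-2i\theta}\bigr).
\]
The mean $[\varphi]$ of a smooth function $\varphi$ on $\RR/\pi\ZZ$ is defined as
follows. In the real type with $\kappa>0$ it is $\varphi(0)$. In the non-real type
it is the constant for which $\varphi+Lh=[\varphi]$ has a smooth solution $h$
(Lemma~\ref{average}). We say that $\tau$ is
\begin{itemize}
\item {\bf filling} if $[X]\geq0$;
\item {\bf transient} if $[X]<0<[V]$, and also in the real type with $\kappa<0$;
\item {\bf recurrent} if $[X]<0$ and $[V]\leq0$.
\end{itemize}
In the real type these three cases are $\kappa\geq8$, $\kappa<4$ and
$4\leq\kappa<8$.
\end{df}

\begin{thm}[Random flower theorem]\label{thmflower}
As $R\to\infty$, the following hold.
\begin{enumerate}
\item In the drift type, $R^{-1}J_\g$ converges almost surely to the ray
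$-(\EE a)[0,\infty]$.
\item In the rotation type, $R^{-1}J_\g$ converges in probability to $\CCI$.
\item Let $\tau$ be of Loewner type. If $\tau$ is recurrent, suppose that
$J_{\ker}(G)=\{\infty\}$, or that all $g\in\G$ have real coefficients and
$J_{\ker}(G)\cap\RRI=\{\infty\}$. Then $R^{-1}J_\g$ converges in law to
$\LS=\LS(B,\beta)$, where $B$ is the centered Brownian motion in $\CC=\RR^2$ such
that $B_1$ has the covariance matrix of $a$.

In the filling case $\LS=\CCI$. In the real type, $\LS=\RRI$ if $\kappa<0$, and
$\LS=\eta\cup\bar\eta$ if $\kappa>0$, where $\eta$ is chordal {\em SLE}$_\kappa$ in
$\HH$ from $0$ to $\infty$.
\end{enumerate}
\end{thm}

The law of the limit can be read from the magnifications of a single Julia set.

\begin{cor}\label{corone}
In the situation of Theorem~\ref{thmflower}-3, let $\Phi$ be a continuous function
on the space of non-empty compact subsets of $\CCI$. Then
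\[
\frac1{\log R}\int_1^R\Phi(r^{-1}J_\g)\,\frac{dr}r\longrightarrow\EE\,\Phi(\LS)
\quad\mbox{in probability.}
\]
\end{cor}

\begin{cor}\label{corpor}
Let $\tau$ be of real Loewner type with $\kappa>0$. For almost every $\g$ there are
$R_k\to\infty$ with $R_k^{-1}J_\g\to\CCI$. Hence $J_\g$ is not porous, is not a
quasicircle, and is not the boundary of a John domain.
\end{cor}

\begin{thm}\label{thmJordan}
Let $\G$ consist of maps $w+a+1/w$ with $a\in[-a_0,a_0]$, where $a_0<2$. Suppose
that $\EE a=0$ and $\kappa=2\EE a^2\in(0,4)$. Then for almost every $\g$, the set
$J_\g$ is a Jordan curve but not a quasicircle, and neither component of $F_\g$ is
a John domain. Moreover, $R^{-1}J_\g$ converges in law to $\eta\cup\bar\eta$, where
$\eta$ is chordal {\em SLE}$_\kappa$ in $\HH$ from $0$ to $\infty$.
\end{thm}

\begin{rem}
Two degenerate cases are left out of Definition~\ref{types}: the case $a\equiv0$,
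and the case $\lambda^2\equiv1$, $\EE a=\beta=0$. We do not know whether the
hypothesis on $J_{\ker}(G)$ can be dropped. We prove convergence of sets, and we do
not claim convergence of parametrized curves.
\end{rem}

\section{Tools}\label{Tools}

{\bf Notation:} For $\g\in\G^\NN$, let $\lambda_k,a_k,b_k$ be the coefficients of
$\g_k$ in \eqref{exp}. Put $\Lambda_n=\lambda_1\cdots\lambda_n$ and
$S_n=\sum_{k\leq n}\Lambda_{k-1}a_k$. The letters $c,C$ denote positive constants
which may change from line to line.

\subsection{Fundamental properties of random Julia sets}

We use freely that $f_{\g,n}^{-1}(J_{\sigma^n\g})=J_\g$, that $F(G)\subset F_\g$ is
forward invariant under $G$, and that $\g\mapsto J_\g$ is lower semicontinuous,
hence Borel (see \cite[\S3]{Su10}).

\begin{lem}\label{perfect}
There is $C$ with the following property. Every $J_\g$ meets $D(0,C)$. If
$\infty\in J_\g$ and $\phi:D(z,r)\to F_\g$ is holomorphic, then
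$|\phi'(z)|\leq Cr^{-1}(|\phi(z)|+1)$.
\end{lem}
\begin{proof}
By \cite[Theorem 1.6]{Su06}, the sets $J_\g$ are uniformly perfect and their
spherical diameters are bounded below, with constants independent of $\g$. This
gives the first assertion. If $\infty\in J_\g$, then by \cite{BP} the hyperbolic
density of each component of $F_\g$ is at least $c/\dist(w,J_\g)$. The second
assertion now follows from the Schwarz lemma.
\end{proof}

\begin{lem}\label{infJ}
In each of the three types, $\infty\in J_\g$ almost surely.
\end{lem}
\begin{proof}
We have $\Lambda_nf_{\g,n}(w)=w+S_n+O(1/w)$. So $\infty\in F_\g$ implies that
$(S_n)$ is bounded. In the drift type $S_n/n\to\EE a\neq0$. In the other types
$S_n$ has bounded increments and $|S_n|^2-n\EE|a|^2$ is a martingale. By optional
stopping, $S_n$ leaves every disk.
\end{proof}

\subsection{Fundamental properties of the Loewner flow}

The set $\{T>t\}$ is open, and $W_t$ is univalent and zero-free on it. If
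$T_z<\infty$, then $\inf_{t<T_z}|W_t(z)|=0$. Put $\rho_t(z)=|W_t'(z)/W_t(z)|$.

\begin{lem}\label{criterion}
Let $D=D(z_0,r)\subset\CC\setminus\{0\}$.
\begin{enumerate}
\item If $D\cap\LS=\emptyset$, then $\rho_t(z_0)\leq4/r$ for all $t<T_{z_0}$.
\item If $\rho_t(z)$ is bounded on $\{(z,t):z\in D,\ t<T_z\}$, then
$D\cap\LS=\emptyset$.
\end{enumerate}
\end{lem}
\begin{proof}
In the first statement $T$ is constant on $D$, and we apply Koebe's one-quarter
theorem. For the second, suppose that $T_{z_2}\leq t<T_{z_1}$ with $z_1,z_2\in D$.
We may take $z_2$ to be the first point of $[z_1,z_2]$ with $T\leq t$. The functions
$\log|W_s|$, $s\leq t$, are uniformly Lipschitz on $[z_1,z_2)$. So $|W_s|\geq c$
there. By continuity $|W_s(z_2)|\geq c$ for $s<T_{z_2}$, which contradicts
$T_{z_2}<\infty$.
\end{proof}

\begin{lem}\label{identify}
\begin{enumerate}
\item If $B_t=\alpha t$ with $\alpha\neq0$, then $\LS(B,0)=-\alpha[0,\infty]$.
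\item If $B$ is an isotropic planar Brownian motion, then $\LS(B,0)=\CCI$ a.s.
\item In the real Loewner type, $\LS$ is as described in
Theorem~\ref{thmflower}-3.
\end{enumerate}
\end{lem}
\begin{proof}
If $\beta=0$, then $T_z<\infty$ exactly on the range of $-B$. This proves 1. It
also proves 2, since the range is dense and has zero area.

Let $\kappa<0$. Then $|\im W_t|$ is non-decreasing, so $T=\infty$ off $\RR$. For
$x>0$ we have $W_t(x)\leq x+B_t$, so $T_x<\infty$, and similarly for $x<0$. Hence
$\LS=\RRI$.

Let $\kappa>0$. In the time $\beta t/2$, our equation is the centered chordal
SLE$_\kappa$ equation. By \cite{RS}, and \cite{LSW} for $\kappa=8$, there is a.s.\ a
curve $\eta$ in $\overline\HH$ tending to $\infty$ with the following properties.
The set $\{T>t\}$ is the unbounded component of
$\CC\setminus(\eta[0,t]\cup\bar\eta[0,t])$, the point $\eta(t)$ lies on its
boundary, and $\eta$ fills $\overline\HH$ if $\kappa\geq8$. So $T$ is constant on any
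disk which misses $\eta\cup\bar\eta$. On the other hand $T\leq t$ at $\eta(t)$, while
$T>t$ at points arbitrarily close to it. Hence $\LS=\eta\cup\bar\eta$.
\end{proof}

For a smooth function $k$ on $\RR/\pi\ZZ$ put
\[
Q_k(\theta)=\EE\bigl(\re(ae^{-i\theta})+k'(\theta)\im(ae^{-i\theta})\bigr)^2 .
\]

\begin{lem}\label{average}
Let $\tau$ be of Loewner type, and let $\varphi$ be smooth on $\RR/\pi\ZZ$.
\begin{enumerate}
\item In the non-real type there is a unique constant $[\varphi]$ such that
$\varphi+Lh=[\varphi]$ has a smooth solution. It is positive if $\varphi\geq0$ and
$\varphi\not\equiv0$.
\item Suppose that the type is non-real, or real with $0<\kappa<8$. If
$[\varphi]<0$, there is a smooth $h\geq0$ with $\varphi+Lh<0$ everywhere. Moreover,
$[Q_k]>0$ for every smooth $k$.
\end{enumerate}
\end{lem}
\begin{proof}
We first show 1. If $Lh$ is constant, it is zero, as we see at a maximum and a
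minimum of $h$. This gives uniqueness. If the values of $a$ do not lie on a line,
then $d>0$. The statement is then the Fredholm alternative, and $[\varphi]$ is the
integral of $\varphi$ against the positive invariant density of $L$.

Otherwise $d=\frac q2\sin^2\theta$ and $\mu(0)=\im\beta\neq0$. Replacing $\theta$ by
$-\theta$, we may assume $\mu(0)>0$. Let $\xi_t$ be the flow of the vector field
$d(\theta)\partial_\theta$, so that $\cot\xi_t(\theta)=\cot\theta-qt/2$. Put
\[
y_\varphi(\theta)=\int_0^\infty\varphi(\xi_{-t}\theta)
\exp\Bigl(-\int_0^t\mu(\xi_{-s}\theta)\,ds\Bigr)dt .
\]
Orbits of the flow spend a uniformly bounded time outside any given neighborhood
of $0$. So the exponential factor decays exponentially in $t$, uniformly in
$\theta$. The $\theta$-derivatives of $\xi_t$ grow polynomially. Hence $y_\varphi$ is
smooth, and $d\,y_\varphi'+\mu y_\varphi=\varphi$. Take
$[\varphi]=\int y_\varphi\big/\int y_1$, and let $h$ be a primitive of
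$[\varphi]y_1-y_\varphi$. The positivity is clear from the formula.

We now show 2. The function $Q_k$ is positive everywhere if the values of $a$ do
not lie on a line, and $Q_k(0)=q>0$ if $a$ is real. So $[Q_k]>0$. In the non-real
type the existence of $h$ follows from 1. In the real type
$L=\frac q2\sin^2\theta\,\partial_\theta^2-(\beta-\frac q2)\sin2\theta\,\partial_\theta$.
With $p=8/\kappa-1>0$, the exponent found in \cite{RS}, direct computation gives
\begin{equation}\label{sinp}
L|\sin\theta|^p=-\tfrac{pq}2|\sin\theta|^{p+2}.
\end{equation}
Since $\varphi(0)<0$, the function $\varphi-A\frac{pq}2|\sin\theta|^{p+2}$ is
negative everywhere for large $A$. Let $h_\e=(\sin^2\theta+\e)^{p/2}$. We have
$|Lh_\e|\leq Ch_\e$ with $C$ independent of $\e$. So $Lh_\e$ converges uniformly to
the right side of \eqref{sinp} as $\e\to0$. Take $h=Ah_\e$ with $\e$ small.
\end{proof}

In the real type we have $L\log|\sin\theta|=-V-\beta$. If $\kappa<0$, put
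$A=(q-4\beta)/(q-2\beta)>0$ and $h=-A\log|\sin\theta|$. Then $X+Lh=A\beta<0$.
Together with Lemma~\ref{average}, this shows that whenever $\tau$ is transient or
recurrent there is a function $h$ with
\begin{equation}\label{h}
h\geq0,\qquad X+Lh\leq-c<0 .
\end{equation}
We fix such an $h$. It is smooth except in the real type with $\kappa<0$.

\begin{lem}\label{flow}
Let $\tau$ be of Loewner type. Let $z\notin\RR$, and put
$\theta_t=\arg W_t(z)\in\RR/\pi\ZZ$. Almost surely the following hold.
\begin{enumerate}
\item If $\tau$ is not filling, then $\rho_t(z)e^{h(\theta_t)}\to0$ as
$t\uparrow T_z$.
\item In the real type with $0<\kappa<8$, we have $\sin\theta_t\to0$ as
$t\uparrow T_z$.
\item If $\tau$ is filling, then $\LS=\CCI$.
\end{enumerate}
\end{lem}
\begin{proof}
By It\^o's formula,
\[
d\log W=W^{-1}dB+(\beta-\tfrac q2)W^{-2}dt,\qquad d\log W'=-\beta W^{-2}dt .
\]
Let $I_t=\int_0^t|W_s|^{-2}ds$. Let $k$ be smooth, or let $k=h$. The processes
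$\log|W_t|$, $\log\rho_t$ and $k(\theta_t)$ have drifts $V\,dI$, $X\,dI$ and
$Lk\,dI$. Their martingale parts have quadratic variation at most $CI_t$. (For the
singular $h$, note that $\im W_t$ has no martingale part.) If $I_t$ were bounded,
$\log|W_t|$ would have a finite limit. Then $T_z=\infty$ and $I_t\to\infty$, a
contradiction. So $I_t\to\infty$, and all these martingale parts are $o(I_t)$.

Statement 1 now follows from \eqref{h}. By \eqref{sinp}, $|\sin\theta_t|^p$ is a
bounded supermartingale and $\int|\sin\theta_t|^{p+2}dI_t<\infty$. This gives 2.

For 3, by Lemma~\ref{identify} we may assume that the type is non-real. Choose $k$
with $X+Lk=[X]$. Then $\log\rho_t+k(\theta_t)=[X]I_t+M_t$, where $M$ is a continuous
local martingale with $d\langle M\rangle=Q_{-k}(\theta_t)\,dI$. Applying
Lemma~\ref{average}-1 to $Q_{-k}$ gives
$\langle M\rangle_t=[Q_{-k}]I_t+o(I_t)\to\infty$. So $\limsup M_t=\infty$, and
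$\rho_t(z)$ is unbounded. By Lemma~\ref{criterion}-1, $z\in\LS$. Apply this to a
countable dense set of $z$.
\end{proof}

\section{Proofs of the main results}\label{Proofs}

We first treat bounded rescaled times. Let $R_j\to\infty$, let $m_j=R_j$ or
$m_j=R_j^2$, and let $\g^j\in\G^\NN$. We say that $(\g^j)$ {\bf converges to}
$(B,\beta_0)$ if, locally uniformly in $t$, the coefficients of $\g^j$ satisfy
\begin{equation}\label{drive}
R_j^{-1}S_{\lfloor m_jt\rfloor}\to B_t,\qquad
R_j^{-2}\sum_{k\leq m_jt}\Lambda_{k-1}^2b_k\to\beta_0t .
\end{equation}

\begin{lem}\label{coupling}
In the drift type, for almost every $\g$ and every $R_j\to\infty$, the constant
sequence $\g$ converges to $(t\EE a,0)$ with $m_j=R_j$.

In the other types, let $R_j\to\infty$ and $m_j=R_j^2$. On a suitable probability
space there are $\g^j$, each with law $\PP$, which converge almost surely to
$(B,\beta_0)$. In the Loewner type $B$ is as in Theorem~\ref{thmflower} and
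$\beta_0=\beta$. In the rotation type $B$ is a non-zero isotropic Brownian motion
and $\beta_0=0$.
\end{lem}
\begin{proof}
The drift type follows from the law of large numbers. In the other types $S_n$ is a
martingale with bounded increments $\zeta_k$. The conditional means of
$|\zeta_k|^2$ and $\zeta_k^2$ are $\EE|a|^2$ and $\Lambda_{k-1}^2q$. For a bounded
Borel function $u$ on $\G$, the strong law for martingales gives
\[
\sum_{k\leq n}\Lambda_{k-1}^2\bigl(u(\g_k)-\EE u\bigr)=o(n).
\]
In the Loewner type $\Lambda_k^2=1$. In the rotation type take $u=\lambda^2-1$. Then
$\sum\Lambda_{k-1}^2u(\g_k)$ telescopes and $\EE u\neq0$, so
$\sum_{k\leq n}\Lambda_{k-1}^2=o(n)$. In both types, taking $u=b$ gives the second
limit in \eqref{drive}. The functional central limit theorem for martingales gives
the first one in law. The Skorokhod coupling theorem \cite[Corollary 6.12]{K}
finishes the proof.
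\end{proof}

\begin{lem}\label{finite}
Suppose that $(\g^j)$ converges to $(B,\beta_0)$, and let $W$ be the flow of
$(B,\beta_0)$. Let $n=\lfloor m_jt\rfloor$. Then
$R_j^{-1}\Lambda_nf_{\g^j,n}(R_jz)\to W_t(z)$ locally uniformly on $\{T>t\}$.
\end{lem}
\begin{proof}
We drop the index $j$. Let $z$ lie in a compact subset of $\{T>t\}$, so that
$|W_s(z)|\geq2c$ for $s\leq t$. Put $u_k=R^{-1}\Lambda_kf_{\g,k}(Rz)$ and
$e_k=|u_k-W_{k/m}(z)|$. Suppose that $k\leq n$ and $e_i\leq c$ for $i<k$. By
\eqref{exp},
\[
u_k=z+R^{-1}S_k+R^{-2}\sum_{i\leq k}\frac{\Lambda_{i-1}^2b_i}{u_{i-1}}+O(kR^{-3}).
\]
Replacing $u_{i-1}$ by $W_{(i-1)/m}(z)$ costs at most $CR^{-2}\sum_{i<k}e_i$. The
functions $s\mapsto1/W_s(z)$ are equicontinuous, and $R^{-2}\sum_{i\leq n}|b_i|$ is
bounded. Approximating by step functions and using \eqref{drive}, we see that the
new sum is uniformly close to $\int_0^{k/m}\beta_0\,ds/W_s(z)$. Hence
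$e_k\leq o(1)+CR^{-2}\sum_{i<k}e_i$. Induction and Gronwall's inequality give
$\max_{k\leq n}e_k\to0$.
\end{proof}

\begin{lem}\label{lower}
Suppose that $(\g^j)$ converges to $(B,\beta_0)$ and that $\infty\in J_{\g^j}$ for
all $j$. Then every open set which meets $\LS(B,\beta_0)$ meets $R_j^{-1}J_{\g^j}$
for all large $j$.
\end{lem}
\begin{proof}
For neighborhoods of $\infty$ this is trivial, and for neighborhoods of $0$ it
follows from Lemma~\ref{perfect}. Suppose that $D(z_0,2r)\subset\CC\setminus\{0\}$
misses $R_j^{-1}J_{\g^j}$ for infinitely many $j$. For these $j$ and all $n$, the map
$\phi(z)=f_{\g^j,n}(R_jz)$ sends this disk into $F_{\sigma^n\g^j}$. By
Lemma~\ref{perfect}, $|\phi'|\leq Cr^{-1}(|\phi|+1)$ on $D(z_0,r)$. Divide by $R_j$
and apply Lemma~\ref{finite}. We get $\rho_t(z)\leq C/r$ for all $z\in D(z_0,r)$ and
$t<T_z$. By Lemma~\ref{criterion}-2, $z_0\notin\LS$.
\end{proof}

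We next need control for all times. Until the end of Proposition~\ref{key}, $\tau$
is of Loewner type and is transient or recurrent.

\medskip\noindent
{\bf Notation:} Put $\|w\|=|\im w|$ in the real type with $\kappa<0$, and
$\|w\|=|w|$ otherwise. Functions of $\theta$ are regarded as functions of $w$
through $\theta=\arg w\bmod\pi$. For a starting point $w$, put $w_n=f_{\g,n}(w)$ and
$N_M=\inf\{n:\|w_n\|\leq M\}$. For a function $u$, put $\Delta u=u(g(w))-u(w)$,
where $g$ has law $\tau$.

\medskip
By \eqref{exp},
\[
\log\frac{\lambda g(w)}w=\frac aw+\frac{b-a^2/2}{w^2}+O(|w|^{-3}),\qquad
\log(\lambda g'(w))=-\frac b{w^2}+O(|w|^{-3}).
\]
Since $\lambda=\pm1$, Taylor's formula gives the following for smooth $k$ and large
$\|w\|$. The variables $\Delta\log|w|$, $\log|wg'(w)/g(w)|$ and $\Delta k$ are
$O(1/|w|)$, and
\begin{equation}\label{step}
\EE\Delta\log|w|\approx\frac V{|w|^2},\qquad
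\EE\log\Bigl|\frac{wg'(w)}{g(w)}\Bigr|\approx\frac X{|w|^2},\qquad
\EE\Delta k\approx\frac{Lk}{|w|^2},
\end{equation}
where $\approx$ means equality up to $O(|w|^{-2}\|w\|^{-1})$. Likewise
$\EE(\Delta(\log|w|+k))^2\approx Q_k/|w|^2$.

In the real type with $\kappa<0$, the bound $\Delta k=O(1/|w|)$ and \eqref{step} also
hold for $k=\log|\sin\theta|$. Indeed $a$ is real, so
$\Delta\log|\im w|\approx\im(b/w)/\im w$, and the mean of this is $-\beta/|w|^2$.

We fix $M_1$ so large that the estimates below hold for $\|w\|\geq M_1$. In
particular, on $\{|w|\geq M_1\}$ every $g\in\G$ is $2$-bi-Lipschitz and satisfies
$|g(w)|\geq\frac34|w|$.

\begin{lem}\label{disk}
There are $s>0$ and $\e_0\in(0,\frac14]$ with the following property. Let
$\|w\|>M\geq M_1$, $\delta>0$ and $0<\e\leq\e_0$. Outside an event of probability
at most $(2\delta e^{h(w)}/\e)^s$, we have
\begin{equation}\label{distortion}
\tfrac12|f_{\g,n}'(w)|\,|z-w|\leq|f_{\g,n}(z)-w_n|\leq\e|w_n|
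\end{equation}
for all $z\in D(w,\delta|w|)$ and all finite $n\leq N_M$.
\end{lem}
\begin{proof}
Put $N=N_M$, $r_n=|wf_{\g,n}'(w)/w_n|$ and $U_n=(r_ne^{h(w_n)})^s$. By \eqref{h} and
\eqref{step}, for $n<N$ the increment of $\log r_n+h(w_n)$ is at most $C/|w_n|$ in
modulus, and its conditional mean is at most $-c/|w_n|^2$. Use $e^x\leq1+x+x^2$ for
$|x|\leq1$. For a small $s\in(0,1)$ there is then $c_1>0$ such that
\[
U_{n\wedge N}+c_1\sum_{i<n\wedge N}\frac{U_i}{|w_i|^2}
\]
is a non-negative supermartingale. By the maximal inequality, it stays below
$(\e/2\delta)^s$ outside an event of the stated probability. Since $h\geq0$, we then
have
\begin{equation}\label{sum}
\delta r_n\leq\frac\e2\quad(n\leq N),\qquad
\sum_{i<N}\frac{\delta r_i}{|w_i|^2}\leq\sum_{i<N}\frac{(\delta r_i)^s}{|w_i|^2}
\leq\frac{\e^s}{c_1}.
\end{equation}
Let $z\neq w$ and $z_n=f_{\g,n}(z)$. We show by induction that
$|z_n-w_n|/|f_{\g,n}'(w)(z-w)|$ lies in $[\frac12,2]$. Suppose this holds for all
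$i\leq n$, where $n<N$. Then $|z_i-w_i|\leq2\delta r_i|w_i|\leq\e|w_i|$. Since
$g''(w)=O(|w|^{-3})$,
\[
z_{i+1}-w_{i+1}=\g_{i+1}'(w_i)(z_i-w_i)\bigl(1+O(\delta r_i|w_i|^{-2})\bigr).
\]
If $\e_0$ is small, then by \eqref{sum} the product of the last factors has modulus
in $[\frac12,2]$. This completes the induction and proves \eqref{distortion}.
\end{proof}

\begin{lem}\label{return}
Let $N'=N_{M_1}$.
\begin{enumerate}
\item If $\tau$ is transient, then $\PP(N'<\infty)\to0$ as $\|w\|\to\infty$.
\item Let $\tau$ be recurrent, and let $H>0$. Then
$\sup_{|w|\leq H}\PP(N'>K)\to0$ as $K\to\infty$. Moreover, the expected number of
$n<N'$ with $|w_n|\leq H$ is bounded uniformly in $w\in\CC$.
\end{enumerate}
\end{lem}
\begin{proof}
In the transient case there is $k$ with $V+Lk\geq c$ such that $\Psi=\log|w|+k$
differs from $\log\|w\|$ by a bounded amount. Indeed, we take $k=\log|\sin\theta|$ in
the real type with $\kappa<0$, and otherwise we apply Lemma~\ref{average}-2 to $-V$.
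As in the previous proof, $\exp(-s\Psi(w_{n\wedge N'}))$ is a supermartingale for
small $s$. So $\PP(N'<\infty)\leq C\|w\|^{-s}$.

In the recurrent case there is a smooth $k$ with $V+Lk\leq0$. This follows from
Lemma~\ref{average}, except in the real type with $\kappa=4$, where $V\equiv0$ and we
take $k=0$. By the same lemma there is a smooth $k_1\geq0$ with $-Q_k+Lk_1<0$. Put
$\Psi=\log|w|+k$ and $u=\log\Psi+k_1/(2\Psi^2)$. For large $|w|$, \eqref{step} and
Taylor's formula give
\[
|w|^2\,\EE\Delta u=\frac{V+Lk}\Psi+\frac{-Q_k+Lk_1}{2\Psi^2}+O(\Psi^{-3})
\leq-\frac c{\Psi^2}.
\]
So, for $|w|>M_1$, the process $u(w_{n\wedge N'})$ is a non-negative
supermartingale, and
\begin{equation}\label{green}
\EE\sum_{n<N'}\bigl(|w_n|\Psi(w_n)\bigr)^{-2}\leq Cu(w).
\end{equation}
Applying \eqref{green} at the first visit to $\{|w|\leq H\}$ bounds the expected
number of visits. Since $u\to\infty$ at $\infty$, an orbit starting in $\{|w|\leq H\}$
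reaches $\{|w|>H'\}$ before $N'$ with a probability which tends to $0$ uniformly as
$H'\to\infty$. The bound on the number of visits to $\{|w|\leq H'\}$ now gives the
remaining assertion.
\end{proof}

The next lemma is the main step in the recurrent case.

\begin{lem}\label{atoms}
Let $\tau$ be recurrent, and put $M=2M_1$ and $N=N_M$. Let $w^j\to\infty$ be
starting points in $\CC$, and suppose that the laws $\nu_j$ of $w^j_N$ converge
weakly to $\nu$. Then $\nu$ has no atoms.
\end{lem}
\begin{proof}
Claim 1: There are two elements of $\G$ which do not commute.

Suppose that all commute. Then so do their affine parts $w\mapsto\lambda^{-1}(w+a)$.
If some $\lambda$ is $-1$, the affine parts have a common fixed point $c\in\CC$. This
means $a+(1-\lambda)c\equiv0$, and taking means gives $c=0$ and $a\equiv0$. If
$\lambda\equiv1$, then
\[
g\circ\tilde g(w)-\tilde g\circ g(w)=(a\tilde b-\tilde ab)w^{-2}+O(w^{-3}).
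\]
Averaging over $\tilde g$ gives $a\beta\equiv0$. Both conclusions are excluded in the
Loewner type. This proves Claim 1.

Consequently, for some integer $l$, the symmetric set
\[
\mathcal P=\{(g,\tilde g)\in\G^2:
|g\circ\tilde g(w)-\tilde g\circ g(w)|\geq|w|^{-l}\mbox{ for all }|w|\geq l\}
\]
has positive $\tau\otimes\tau$ measure. Note also that
$|g\circ\tilde g-\tilde g\circ g|\leq C$ near $\infty$ for all pairs. Now suppose that
$\alpha=\nu(\{y\})>0$.

Claim 2: For each $r\in(0,1)$ there is $r'\in(0,r)$ such that, for all large $j$, the
orbit of $w^j$ visits $\{r'\leq|z-y|\leq r\}$ before $N'$ with probability at least
$\alpha/2$.

Choose $m$ with $(1-(\tau\otimes\tau)(\mathcal P))^m<\alpha/8$. Let $H$ be large, let
$w=w^j$ with $|w|>H$, and put $n_0=N_H$ and $n_1=n_0+2m$. These times are a.s.\ finite
by Lemma~\ref{return}. Among the pairs $(\g_{n_0+2i-1},\g_{n_0+2i})$, $1\leq i\leq m$,
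take the first one which lies in $\mathcal P$, if there is one, and exchange its two
entries. Call the resulting sequence $\g^*$, and put $w_n^*=f_{\g^*,n}(w)$. Since $n_0$
is a stopping time and $\mathcal P$ is symmetric, $\g^*$ has law $\PP$.

For large $H$, both orbits stay in $\{H/2\leq|z|\leq2H\}$ from $n_0$ to $n_1$. An
exchange takes place with probability at least $1-\alpha/8$, and then
\[
c_H:=4^{-m}(2H)^{-l}\leq|w_{n_1}^*-w_{n_1}|\leq4^mC .
\]
After $n_1$ the two sequences agree. Apply Lemma~\ref{disk} at time $n_1$, with
$\delta=4^{m+1}C/H$ and $\e=\min(\e_0,r/2M)$. As $h$ is bounded, we can fix $H$ so
large that the exceptional event has probability less than $\alpha/8$. By
Lemma~\ref{return}, we can then fix $K$, independent of $j$, with
$\PP(N-n_1>K)<\alpha/8$. Outside these three exceptional events,
\eqref{distortion} gives
\[
2r':=2^{-K-1}c_H\leq|w_N^*-w_N|\leq r/2,\qquad
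|w_n^*|\geq\tfrac9{16}M>M_1\quad(n\leq N).
\]
For large $j$ we have $\PP(|w_N-y|<r')>7\alpha/8$. So with probability at least
$\alpha/2$ the orbit under $\g^*$ makes the required visit. This proves Claim 2.

Applying Claim 2 repeatedly, we obtain arbitrarily many disjoint annuli in
$\{|z|\leq M+1\}$. For large $j$, each of them is visited before $N'$ with probability
at least $\alpha/2$. This contradicts Lemma~\ref{return}-2.
\end{proof}

Put $Y=\RRI$ if $\tau$ is recurrent and we are using the hypothesis on real maps in
Theorem~\ref{thmflower}-3. Put $Y=\CCI$ otherwise. In both cases $Y$ is forward
invariant under $G$.

\begin{prop}\label{key}
Assume the hypotheses of Theorem~\ref{thmflower}-3, and put
$D_\delta(w)=D(w,\delta e^{-h(w)}|w|)$. Then
\[
\lim_{\delta\to0}\ \limsup_{w\in Y\cap\CC,\ \|w\|\to\infty}
\PP\bigl(J_\g\cap D_\delta(w)\neq\emptyset\bigr)=0 .
\]
\end{prop}
\begin{proof}
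Let $\tau$ be transient. If $N'=\infty$ and \eqref{distortion} holds on $D_\delta(w)$
with $\e=\e_0$, then all images of this disk omit $D(0,M_1/2)$. So the disk lies in
$F_\g$ by Montel's theorem. The assertion follows from Lemmas~\ref{disk} and
\ref{return}-1.

Let $\tau$ be recurrent, and let $M$ and $N$ be as in Lemma~\ref{atoms}. Let
$E_\g=\bigcup_nf_{\g,n}^{-1}(\infty)$. This is a countable set.

Claim: $\PP(y\in J_\g\setminus E_\g)=0$ for every $y\in Y$.

The compact set $Y_M=Y\cap\{|w|\leq M\}$ misses $J_{\ker}(G)$. So each of its points is
sent into the open set $F(G)$ by some element of $G$. By continuity and compactness,
there are $m$ and $c$ such that from any point of $Y_M$ the orbit enters $F(G)$ within
$m$ steps with probability at least $c$. By Lemma~\ref{return}-2, an orbit which never
hits $\infty$ a.s.\ visits $Y_M$ infinitely often. So it a.s.\ enters $F(G)$, and then
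$y\in F_\g$. This proves the claim.

Suppose that the proposition fails. Then there are $\alpha>0$, $\delta_j\to0$ and
$w^j\to\infty$ in $Y\cap\CC$ such that $J_\g$ meets $D_{\delta_j}(w^j)$ with probability
at least $\alpha$. We may assume that $\nu_j\to\nu$, where $\nu$ is supported on $Y_M$.
For $\e\leq\e_0$ put $\psi_\e(y)=\PP(\dist(y,J_\g)\leq\e M)$. Lemma~\ref{disk} and the
strong Markov property at $N$ give $\alpha\leq o(1)+\int\psi_\e\,d\nu_j$. Since
$\psi_\e$ is upper semicontinuous, $\alpha\leq\int\psi_\e\,d\nu$. Let $\e\to0$. By the
claim, Fubini's theorem and Lemma~\ref{atoms},
\[
\alpha\leq\int\PP(y\in J_\g)\,d\nu(y)\leq\EE\,\nu(E_\g)=0 .
\]
This is a contradiction.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{thmflower}:}
Let $R_j\to\infty$. Take $\g^j$ and $(B,\beta_0)$ from Lemma~\ref{coupling}, and put
$Z_j=R_j^{-1}J_{\g^j}$ and $\LS=\LS(B,\beta_0)$. The set $\LS$ was identified in
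Lemmas~\ref{identify} and \ref{flow}. By Lemmas~\ref{infJ} and \ref{lower} and
compactness, for each $\e>0$ the set $\LS$ a.s.\ lies in the $\e$-neighborhood of $Z_j$
for all large $j$. This settles the rotation type and the filling case, where
$\LS=\CCI$. In the other cases we must prove the opposite inclusion.

Suppose we have the drift type, and put $\alpha=\EE a$. Let $D\subset\CC$ be a closed
disk which misses the ray. There is $c$ with $|Rz+n\alpha|\geq2c(R+n)$ for all
$z\in D$, $R>0$ and $n\geq0$. Let $w=Rz$ with $R$ large. If $|w_k|\geq c(R+k)$ for
$k<n$, then
\[
|w_n-Rz-n\alpha|\leq|S_n-n\alpha|+Cn/R .
\]
Almost surely $|S_n-n\alpha|\leq C(\g)+cn/2$ for all $n$. So for large $R$ the right
side is at most $c(R+n)$, and by induction $|w_n|\geq c(R+n)$ for all $n$. Hence the
interior of $RD$ lies in $F_\g$. This proves statement 1.

Suppose that $\tau$ is transient or recurrent. Let $D\subset\CC\setminus\{0\}$ be a
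closed disk with center $z\notin\RR$. We claim that
\begin{equation}\label{upper}
\mathrm{Prob}\bigl(D\cap\LS=\emptyset,\ D\cap Z_j\neq\emptyset\bigr)\to0 .
\end{equation}
Let $\alpha>0$. By Proposition~\ref{key} there are $\delta$ and $H$ such that $J_\g$
meets $D_\delta(w)$ with probability less than $\alpha$ whenever $w\in Y\cap\CC$ and
$\|w\|>H$. Let $n_j$ be the first $n$ for which $f_{\g^j,n}(R_jD)$ is contained in one
of these disks. It is a stopping time for $\g^j$. By the strong Markov property,
\[
\mathrm{Prob}(n_j<\infty,\ D\cap Z_j\neq\emptyset)\leq\alpha .
\]
So it suffices to show that, a.s.\ on the event $D\cap\LS=\emptyset$, we have
$n_j<\infty$ for all large $j$.

On this event $T$ is constant on a larger concentric disk, and $\log W_t$ is univalent
there for $t<T_z$. By Koebe's distortion theorem,
$|\log W_t-\log W_t(z)|\leq C\rho_t(z)$ on $D$, with a random $C$ independent of $t$.
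By Lemma~\ref{flow}, there are $t<T_z$ and $x\in Y\cap\CC$ with $\|x\|>0$ such that
$W_t(D)\subset D_{\delta/2}(x)$. Here $x=W_t(z)$ if $Y=\CCI$. If $Y=\RRI$, we take
$x=\re W_t(z)$ and use Lemma~\ref{flow}-2 and the boundedness of $h$. By
Lemma~\ref{finite}, for large $j$ and $n=\lfloor R_j^2t\rfloor$ we have
$f_{\g^j,n}(R_jD)\subset D_\delta(\Lambda_nR_jx)$, where $\Lambda_n=\pm1$. So
$n_j<\infty$, and \eqref{upper} follows.

Finally, cover $\{\e\leq|z|\leq1/\e\}$ by finitely many such disks of spherical
diameter less than $\e$. Since $0,\infty\in\LS$, \eqref{upper} and the first paragraph
show that $d_H(Z_j,\LS)\to0$ in probability. \qed

\medskip\noindent{\bf Proof of Theorem~\ref{thmSLE}:}
If $g(z)=\lambda(z+Az^2+A'z^3+\cdots)$, then
\[
1/g(1/w)=\lambda^{-1}\bigl(w-A+(A^2-A')/w+O(w^{-2})\bigr).
\]
Here $A=\lambda g''(0)/2$ and $A^2-A'=-Sg(0)/6$. After a real translation,
$a=\EE A-A$. So the conjugated system is of real Loewner type, with
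$q=\frac14\Var g''(0)$ and $\beta=-\frac16\EE\,Sg(0)$, and $2q/\beta$ equals
\eqref{kappa}. A translation does not affect the scaling limit. By
Theorem~\ref{thmflower}, $R\,J_\g\to1/\LS$ in law. The set $\LS$ has the same law as
$-\LS$, and $-1/w$ maps $(\HH,0,\infty)$ conformally onto $(\HH,\infty,0)$. \qed

\medskip\noindent{\bf Proof of Corollary~\ref{corone}:}
For $U>0$, the function
$\Phi_U(K)=\bigl|U^{-1}\int_0^U\Phi(e^{-u}K)\,du-\EE\Phi(\LS)\bigr|$ is continuous. So
$\EE\Phi_U(r^{-1}J_\g)\to\EE\Phi_U(\LS)$ as $r\to\infty$. Cut $[0,\log R]$ into
intervals of length $U$. We see that the upper limit of the $L^1$ error in the corollary
is at most $\EE\Phi_U(\LS)$. Now $r^{-1}\LS(B,\beta)=\LS(r^{-1}B_{r^2\cdot},\beta)$, and
Brownian scaling is an ergodic flow. So $\EE\Phi_U(\LS)\to0$ as $U\to\infty$. \qed

\medskip\noindent{\bf Proof of Corollary~\ref{corpor}:}
Since $\g_1(w)=\pm w+O(1)$, the function $\liminf_{R\to\infty}d_H(R^{-1}J_\g,\CCI)$ is
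$\sigma$-invariant. So it is a.s.\ constant. By the support theorem \cite{TY},
SLE$_\kappa$ begins by following any given simple arc from $0$ in $\HH$ as closely as we
like, with positive probability. Hence $d_H(\LS,\CCI)<\e$ with positive probability,
for each $\e>0$. By Lemmas~\ref{infJ}, \ref{coupling} and \ref{lower}, the probability
that $d_H(j^{-1}J_\g,\CCI)<2\e$ is bounded below for large $j\in\NN$. So with positive
probability this occurs for infinitely many $j$, and the constant is at most $2\e$.
Thus it is $0$. The last assertion holds because quasicircles and boundaries of John
domains are porous. \qed

\medskip\noindent{\bf Proof of Theorem~\ref{thmJordan}:}
Here $\lambda=b=1$. By Theorem~\ref{thmflower} and Corollary~\ref{corpor}, we only have
to show that $J_\g$ is a.s.\ a Jordan curve. For $g\in\G$ we have $g(1/w)=g(w)$. So
$J_\g$ is invariant under $w\mapsto1/w$. Moreover,
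\begin{equation}\label{im}
\im g(w)=(1-|w|^{-2})\im w .
\end{equation}

Step 1: Almost surely $c(\g):=\inf\{|\im w|:w\in J_\g,\ 1\leq|w|<\infty\}>0$.

The function $\phi(x)=x+x/(x^2+1)$ is increasing. Put $\Sigma(x)=\{\re w>x,\ |\im w|<1\}$.
For $x\geq1$ we have $g(\Sigma(x))\subset\Sigma(\phi(x)+a)$. Let
$x_{n+1}=\phi(x_n)+a_{n+1}$, and choose $s>0$ with $(s+1)\EE a^2<2$. By Taylor's formula,
$\EE(\phi(x)+a)^{-s}\leq x^{-s}$ for large $x$. So, for large $x_0$, with positive
probability $x_n\geq1$ for all $n$. In that event $\Sigma(x_0)\subset F_\g$.

For $x>0$ we have $g(x)\geq\max(2-a_0,x+a)$. So a sufficiently long run of maps with
$a\geq c>0$ sends $(0,\infty)$ into $(x_0,\infty)$. By ergodicity, there is a.s.\ a time
$n$ which ends such a run and satisfies $\Sigma(x_0)\subset F_{\sigma^n\g}$. The open set
$f_{\g,n}^{-1}(\Sigma(x_0))\subset F_\g$ then contains $(0,\infty)$ and $\Sigma(x_0+2n)$.
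The negative axis is treated in the same way. This proves Step 1.

With Lemma~\ref{infJ}, we get $J_{\sigma^n\g}\cap\RRI=\{0,\infty\}$ for all $n$, almost
surely. Choose $c_0>0$ with $\PP(c(\g)\geq c_0)>0$, and call $k$ {\em good} if
$c(\sigma^k\g)\geq c_0$. Almost surely there are infinitely many good times, and
$S_n=O(\sqrt{n\log n})$. We fix a $\g$ with all these properties. Let
$E_\g=\bigcup_nf_{\g,n}^{-1}(\infty)$. If $w\in J_\g\setminus E_\g$, then no $w_n$ is real
or of modulus one. By \eqref{im}, $\im w_n$ and $\im w_{n+1}$ have opposite signs exactly
when $|w_n|<1$.

Step 2: If $w\in J_\g\setminus E_\g$, then $|w_n|<1$ infinitely often.

Otherwise $|\im w_n|$ is eventually decreasing, and it is at least $c_0$ at all large good
times. By \eqref{im}, $\sum|w_n|^{-2}<\infty$. We have $w_n=w+S_n+\sum_{i<n}1/w_i$, and the
last sum is $O(\sqrt n)$ by the Cauchy--Schwarz inequality. So $|w_n|^2=O(n\log n)$, which
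contradicts the convergence of the series.

Step 3: A point $w\in J_\g\setminus E_\g$ is determined by the signs of the $\im w_n$.

Let $\Omega=\CC\setminus\{x\in\RR:|x|\geq2-a_0\}$ and
$K=\{|z|\leq1,\ |\im z|\geq c_0|z|^2\}$. Then $K$ is a compact subset of $\Omega$. For a
large good time $k$, let $i\leq k$ be the last time with $|w_i|<1$. If $i=k$, then
$|\im(1/w_i)|\geq c_0$ by symmetry. If $i<k$, then \eqref{im} gives
$c_0\leq|\im w_k|\leq|\im w_{i+1}|\leq|\im(1/w_i)|$. In both cases $w_i\in K$. The time $i$
depends only on $k$ and on the signs, and $i\to\infty$ as $k\to\infty$ by Step 2. So two
points $w,\tilde w$ with the same signs lie in $K$ simultaneously infinitely often.

Each $g\in\G$ has two inverse branches on $\Omega$, with values in $\HH$ and in $-\HH$.
They are non-surjective self-maps of the simply connected domain $\Omega$. So they do not
increase its hyperbolic distance, and on $K$ they contract it by a uniform factor. Hence the
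hyperbolic distance from $w_n$ to $\tilde w_n$ is non-decreasing and bounded, and it grows by
a definite factor infinitely often. Therefore $w=\tilde w$.

Step 4: Put $\epsilon_n=0$ if $w_n\in\HH\cup\{\infty\}$, and $\epsilon_n=1$ if
$w_n\in(-\HH)\cup\{0\}$. Define $\Pi:J_\g\to\RR/\ZZ$ by
$\Pi(w)=\sum_{n\geq0}\epsilon_n2^{-n-1}$.

The map $\Pi$ is clearly continuous at points outside $E_\g$. Points of $J_\g$ near $\infty$
have codes beginning with $00\cdots0$ or $11\cdots1$. Points near $0$ have codes beginning with
$01\cdots1$ or $10\cdots0$. So $\Pi$ is continuous at $\infty$ and at $0$, and hence at the
preimages of $0$. Each point of $\Omega$ has exactly one preimage in each half-plane, so $\Pi$
maps $E_\g$ bijectively onto the dyadic rationals. By Steps 2 and 3, it maps
$J_\g\setminus E_\g$ injectively into their complement. The image of $\Pi$ is compact and
dense. Hence $\Pi$ is a homeomorphism onto $\RR/\ZZ$. \qed

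\section{Construction of examples}\label{Const}

In the first three examples the two maps are chosen with equal probabilities.

\begin{ex}[Every $\kappa$]
Let $\kappa>0$ and $g_\pm(z)=z\pm z^2+(1-2/\kappa)z^3$. Then $\Var g''(0)=4$ and
$Sg_\pm(0)=-12/\kappa$, so \eqref{kappa} returns $\kappa$. If $\kappa\geq4$, positive numbers
tend to $\infty$ under $g_+$, and negative numbers do so under $g_-$. Since $\infty\in F(G)$,
we get $J_{\ker}(G)\cap\RRI=\{0\}$. So Theorem~\ref{thmSLE} applies for every $\kappa>0$.
\end{ex}

\begin{ex}[Unicritical polynomials]
Let $d\geq2$, $g_+(z)=(1+z/d)^d-1$ and $g_-(z)=-g_+(-z)$. Then $g_\pm''(0)=\pm(d-1)/d$ and
$Sg_\pm(0)=-(d^2-1)/(2d^2)$. The hypothesis on $J_{\ker}(G)$ holds as before. So
Theorem~\ref{thmSLE} applies with $\kappa=6(d-1)/(d+1)$. The degrees $2$, $3$ and $5$ give
SLE$_2$, SLE$_3$ and SLE$_4$.
\end{ex}

\begin{ex}[Jordan curves]
For each $\kappa\in(0,4)$, the maps $w\pm\sqrt{\kappa/2}+1/w$ satisfy the hypotheses of
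Theorem~\ref{thmJordan}.
\end{ex}

\begin{ex}[Postcritically bounded semigroups]
Let $g_t(z)=-z+tz^2$, where $t$ has any law on $[1,4]$ which is not a point mass. Each $g_t$
maps $[-\frac14,\frac12]$ into itself, and this interval contains the critical value $-1/(4t)$.
So $G$ is postcritically bounded, and every $J_\g$ is connected \cite[\S3]{Su10}.
Theorem~\ref{thmSLE} applies with $\kappa=2\Var t/\EE t^2\in(0,2)$. By Corollary~\ref{corpor},
the basin of infinity is a.s.\ not a John domain. Thus SLE appears within the class of
semigroups considered in \cite{Su10} once semi-hyperbolicity is dropped.
\end{ex}

\begin{ex}[Rotation type]
Let $g(z)=\lambda z+z^2$, where the law of $\lambda$ on the unit circle has at least three
points in its support. In the coordinate $1/z$ we have $a=-1/\lambda$ before normalization. No
translation makes $a\equiv0$, because $c\lambda(1-\lambda)=1$ has at most two roots $\lambda$.
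So $R\,J_\g\to\CCI$ in probability, even if every $g\in\G$ has a Siegel disk at $0$.
\end{ex}

\end{document}
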